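\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{remark}{\par\medskip\noindent{\bf Remark.}}{\par\medskip}

\begin{document}
\title[Growth of Gelfand--Fuks cohomology]
{Growth of the Gelfand--Fuks cohomology of Hamiltonian and
divergence-free vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lie algebras of formal Hamiltonian and of formal
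divergence-free vector fields in $D\geq2$ variables have infinite
dimensional cohomology. For almost all admissible weights $w$, the
logarithm of the dimension of the weight $w$ part is of exact order
$w^{D/(D+1)}$. The Betti numbers grow at least exponentially. The proof
rests on an asymptotic formula for the Euler characteristic, obtained from
its expansion in cycles.
\end{abstract}

\maketitle

\section{Introduction}\label{s-intro}

Let $\g$ be a transitive Lie algebra of formal vector fields in $D$
variables. Formal geometry \cite{GK} turns the continuous cohomology of
$\g$ into characteristic classes of manifolds and foliations carrying the
corresponding structure. The basic examples are Cartan's four series: all
vector fields, contact fields, Hamiltonian fields and divergence-free
fields. In each case the cochain complex is a direct sum of finite
dimensional subcomplexes, labelled by an integer $w$, the {\em weight}.
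The first two algebras contain an Euler field, so only $w=0$ contributes
and the cohomology is finite dimensional (see \cite{GF}, \cite{Fu}). The
other two contain no such field, and no weight can be discarded in advance.

The Hamiltonian case was raised by Gelfand in 1970 \cite{G}. It soon turned
out that positive weights do contribute. Let $\h\subset\g$ be the
subalgebra of linear fields, and let $\chi_w$ be the Euler characteristic
of $H^\bullet(\g,\h)_w$, the weight $w$ part of the relative cohomology.

\begin{thm}[Gelfand--Kalinin--Fuks \cite{GKF}, Perchik \cite{P}]
For Hamiltonian vector fields in two variables, $H^7(\g,\h)_8\neq0$ and
\[
\sum_w\chi_wt^w=t^{-2}+2-t^8-t^{14}-t^{22}-t^{28}+t^{30}-t^{32}+\cdots.
\]
\end{thm}

Metoki \cite{Me} found a class of degree $9$ and weight $14$, and further
weights were studied by machine computation \cite{KM}, \cite{MNK}. The
stable range, where $D$ is large compared with the degree or the weight, is
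treated in \cite{GS} and, through graph cohomology, in \cite{K}. For fixed
$D$ these results give finitely many classes. Feigin \cite{Fe} and Shoikhet
\cite{Sh} approached the problem by deforming the Poisson algebra to the
Weyl algebra. As far as we know, it has remained open for every $D\geq2$
whether the cohomology is infinite dimensional; see \cite{KM}, \cite{MSS}
for the Hamiltonian case.

In this paper we answer the question, for both series and all $D$, and we
find the order of growth. Set $\nu=2$, $\lambda=\zeta(D+1)$ in the
Hamiltonian case and $\nu=D$, $\lambda=(D-1)\zeta(D+1)$ in the
divergence-free case. The cohomology vanishes unless $\nu$ divides $w$.
Put
\begin{gather*}
\gamma=\frac D{D+1},\qquad \varphi=\frac\pi{D+1},\\
\kappa_-=\gamma^{-1}(D\lambda)^{\frac1{D+1}}\cos\varphi,\qquad
\kappa_+=\gamma^{-1}\bigl((1-2^{-D})D\lambda\bigr)^{\frac1{D+1}}.
\end{gather*}

\begin{thm}\label{t-main}
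Let $\g$ be the Lie algebra of formal Hamiltonian or of formal
divergence-free vector fields in $D\geq2$ variables. Let $H$ be either
$H^\bullet(\g)$ or $H^\bullet(\g,\h)$.
\begin{enumerate}
\item[(i)] As $w\to\infty$ along a subset of density one of $\nu\NN$,
\[
(\kappa_--o(1))\,w^\gamma\leq\log\dim H_w\leq(\kappa_++o(1))\,w^\gamma.
\]
The same bounds hold for $\log\dim(H_w\oplus H_{w+\nu})$ as $w\to\infty$
along all of $\nu\NN$.
\item[(ii)] There is $b>0$ such that $\sum_{p\leq K}\dim H^p\geq e^{bK}$
for all large $K$. In particular $H$ is infinite dimensional, and it is not
finitely generated as an algebra.
\item[(iii)] $H^p\neq0$ for infinitely many even $p$ and for infinitely
many odd $p$.
\end{enumerate}
\end{thm}

Our first step resembles the proof of the local
Riemann--Roch--Hirzebruch theorem by Feigin, Felder and Shoikhet
\cite{FFS}. They compute the value on $1$ of the trace cocycle of the Weyl
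algebra, working relative to the linear symplectic algebra. Invariance
reduces the computation to diagonal matrices. The result is then a sum over
unions of cycles, so its generating function is an exponential, and the
$\hat{\mathrm A}$-genus comes out. We compute the supertrace
of $1$ on the whole relative complex, in place of a single cocycle; their
explicit cocycle is not needed. A cycle of length $m$ now contributes an
$\hat{\mathrm A}$-genus divided by an Euler class, both evaluated at $m$
times a diagonal matrix. The leading terms add up to $\zeta(D+1)$ divided by
the Euler class.

The integral formula obtained in this way (Sect.~\ref{s-cycles}) is, in the
Hamiltonian case, a form of Perchik's constant term formula \cite{P}. What
is new is its asymptotic evaluation, Theorem \ref{t-asym}. The integrand is
very small where the cochains accumulate, because of cancellation between
even and odd degrees. But an elementary inequality shows that it has two
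large maxima at complex conjugate points, and that these are saddle points.
The analysis is a several variable relative of Wright's work on plane
partitions \cite{W}. The use of asymptotics of Euler characteristics to
detect large cohomology goes back to Harer and Zagier \cite{HZ}; see also
\cite{BV}.

Theorem \ref{t-main} is deduced in Sect.~\ref{s-growth}, where we also draw
a consequence for the Weyl algebra. The method produces no explicit
cocycles, and it does not decide whether the new classes are non-zero on
some foliation.

\section{The Euler characteristic as a sum over cycles}\label{s-cycles}

\subsection{The Lie algebras}
We work over $\CC$; the real forms have the same Betti numbers. A formal
vector field is an expression $\sum f_k\,\partial/\partial y_k$ with
$f_k\in\CC[[y_1,\dots,y_D]]$. We treat two cases together.
\begin{enumerate}
\item[(H)] $D=2n$ and $\g$ consists of the fields preserving
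$\sum_j dy_{2j-1}\wedge dy_{2j}$. We set $G=\mathrm{Sp}(n)$, the compact
symplectic group, $c=1$, and
$\ft=\{\theta\in\RR^D:\theta_{2j}=-\theta_{2j-1}\text{ for all }j\}$.
\item[(S)] $\g$ consists of the fields preserving
$dy_1\wedge\cdots\wedge dy_D$. We set $G=\mathrm{SU}(D)$, $c=D-1$, and
$\ft=\{\theta\in\RR^D:\sum\theta_k=0\}$.
\end{enumerate}
In both cases $\lambda=c\,\zeta(D+1)$, and $G$ contains exactly $\nu$
scalar matrices. The diagonal matrices $e^{\ii\theta}$, $\theta\in\ft$,
form a maximal torus $T$ of $G$. We write $\mathsf W$ for the Weyl group,
$\Delta(\theta)$ for the product of the positive roots, and
$\one=(1,\dots,1)$.

We have $\g=\prod_{k\geq-1}\g_k$, where the fields in $\g_k$ have
homogeneous coefficients of degree $k+1$. Then $\h=\g_0$ is the
complexified Lie algebra of $G$, the space $\g_{-1}$ is spanned by the
$\partial/\partial y_k$, and $d_k=\dim\g_k=O(k^{D-1})$.

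\subsection{The cochain complexes}
The complexes of continuous cochains are
\[
C(\g)=\wedge\Bigl(\bigoplus_{k\geq-1}\g_k^*\Bigr),\qquad
C(\g,\h)=\Bigl(\wedge\bigoplus_{k\neq0}\g_k^*\Bigr)^G.
\]
Give $\g_k^*$ the weight $k$. The differential preserves the weight. Since
$\g_{-1}$ and $\g_0$ are finite dimensional, so are the subcomplexes
$C(\g)_w$ and $C(\g,\h)_w$ of weight $w$. The connected group $G$ acts
trivially on cohomology, and its scalar matrices act on weight $w$ through
a character which is trivial only if $\nu\mid w$. Hence the other weights
do not contribute.

\begin{lemma}\label{l-degree}
There is a constant $C_1$ such that $C^p(\g)_w=0$ whenever $w\geq1$ and
$p>C_1w^\gamma$.
\end{lemma}

\begin{proof}
Choose a homogeneous basis and let $K\geq1$. A non-zero exterior monomial
of weight $w$ has $O(K^D)$ factors of weight at most $K$, and at most
$(w+D)/K$ other factors. Take $K=w^{1/(D+1)}$.
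\end{proof}

\subsection{The contribution of one cycle}
For $\epsilon\in\CC$ and $\theta\in\ft_\CC$ put
$z=\epsilon\one+\ii\theta\in\CC^D$. Let $g(z)$ be the automorphism of $\g$
induced by $y_k\mapsto e^{-z_k}y_k$. It multiplies
$y^a\partial/\partial y_l$ by $e^{z_l-a\cdot z}$. On $\g_k$ it is
$e^{-k\epsilon}$ times the action of an element of $T_\CC$. Set
\[
f(z)=\sum_{k\geq1}\tr\bigl(g(z)|\g_k\bigr).
\]

\begin{lemma}\label{l-char}
Let $r=\re\epsilon>0$ and $\theta\in\ft$. Then
$|f(z)|\leq f(r\one)\leq C_2r^{-D}$, with $C_2$ independent of $r$.
Moreover
\begin{equation}\label{e-char}
f(z)=\frac{R(z)}{\prod_{k=1}^D(1-e^{-z_k})}-R_0(z),
\end{equation}
where $R$, $R_0$ are Laurent polynomials in $e^{z_1},\dots,e^{z_D}$ and
$R(0)=c$.
\end{lemma}

\begin{proof}
The eigenvalues of $g(z)$ on $\g_k$ have modulus $e^{-kr}$. Together with
$d_k=O(k^{D-1})$ this gives the bounds. In case (H) the field with
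Hamiltonian $y^a$ has eigenvalue $e^{2\epsilon-a\cdot z}$, and
$2\epsilon=z_1+z_2$. So we take $R=e^{z_1+z_2}$. In case (S), $\g$ is the
kernel of the divergence, which is equivariant and maps vector fields onto
functions. So we take $R=\sum_l e^{z_l}-1$. In both cases $R_0$ removes the
finitely many terms of weight $\leq0$.
\end{proof}

With $\hat{\mathrm A}(z)=\prod_k\frac{z_k/2}{\sinh(z_k/2)}$, the first term
of \eqref{e-char} is
$R(z)\,e^{D\epsilon/2}\hat{\mathrm A}(z)/(z_1\cdots z_D)$. This is the
quotient mentioned in the Introduction.

\subsection{Formula for the Euler characteristic}
Define
\begin{equation}\label{e-L}
L(z)=-\sum_{m\geq1}\frac{f(mz)}m,\qquad
B(z)=\prod_{\alpha>0}\bigl|1-e^{\ii\alpha(\theta)}\bigr|^2\,
\prod_{k=1}^D(1-e^{z_k}),
\end{equation}
where $\alpha$ runs over the positive roots. Let
$\TT\subset\mathrm U(1)^D$ be the torus of all $x=e^{\ii\beta}$ with
$\beta\in\RR\one+\ft$. Multiplication $\mathrm U(1)\times T\to\TT$ is a
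covering of degree $\nu$. For fixed $r>0$ and $z=r\one+\ii\beta$, the
functions $L$, $B$ and $e^{\nu\epsilon}$ depend only on $x$.

\begin{proposition}\label{p-int}
For every $r>0$ and $w\in\nu\ZZ$,
\begin{equation}\label{e-int}
\chi_w=\frac1{|\mathsf W|}\int_\TT e^{w\epsilon+L(z)}B(z)\,dx,
\end{equation}
where $dx$ is the Haar measure of volume one.
\end{proposition}

\begin{proof}
Let $V=\bigoplus_{k\geq1}\g_k$. The trace of $g(z)$ on $\wedge^pV$ is the
average over $\sigma\in S_p$ of $\mathrm{sign}(\sigma)$ times a product
over the cycles of $\sigma$, a cycle of length $m$ giving $f(mz)$. There
are $p!/\prod_m\ell_m!\,m^{\ell_m}$ permutations with $\ell_m$ cycles of
length $m$ for each $m$. Therefore
\[
\sum_p(-1)^p\tr\bigl(g(z)|\wedge^pV\bigr)
=\prod_{m\geq1}\sum_{\ell\geq0}\frac1{\ell!}
\Bigl(-\frac{f(mz)}m\Bigr)^\ell=e^{L(z)}.
\]
All sums converge absolutely by Lemma \ref{l-char}. The supertrace on
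$\wedge\g_{-1}$ is $\prod_k(1-e^{z_k})$. A representation of $G$ and its
dual have equally many invariants, so Weyl's integration formula gives
\[
\sum_w\chi_we^{-w\epsilon}
=\frac1{|\mathsf W|}\int_Te^{L(z)}B(z)\,d\theta,
\]
where $d\theta$ gives $T$ volume one. Extract the Fourier coefficient in
$\im\epsilon$, and push the integral forward from $\mathrm U(1)\times T$
to $\TT$.
\end{proof}

\section{Asymptotics of the Euler characteristic}\label{s-asym}

\subsection{Statement of the result}
Let $N=\dim\h+1$ and
\[
\Phi(\epsilon)=L(\epsilon\one)=\sum_{k\geq1}d_k\log(1-e^{-k\epsilon}),
\qquad \rho=\rho(w)=\Bigl(\frac{D\lambda}w\Bigr)^{\frac1{D+1}}.
\]
We introduce the positive definite quadratic form
\[
q(\xi,v)=\frac\lambda2\Bigl(D(D+1)\xi^2+\sum_{k=1}^Dv_k^2\Bigr),\qquad
(\xi,v)\in\RR\times\ft,
\]
and the constants
\[
a=\frac\nu{\pi|\mathsf W|}\int_{\RR\times\ft}e^{-q(\xi,v)}\Delta(v)^2\,
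d\xi\,dv>0,\qquad \psi_0=D(\pi+\varphi)+\frac{N\varphi}2.
\]
Here $dv$ is the Lebesgue measure on $\ft$ which gives $T$ volume one.

\begin{thm}\label{t-asym}
For large real $w$ the equation $\Phi'(\epsilon)=-w$ has a solution
$\epsilon_w\sim\rho e^{\ii\varphi}$ depending smoothly on $w$. Put
\begin{gather*}
F(w)=w\epsilon_w+\Phi(\epsilon_w),\\
A(w)=a\,\rho^{D+N(D+2)/2}e^{\re F(w)},\qquad \psi(w)=\im F(w)+\psi_0.
\end{gather*}
Then the following hold as $w\to\infty$.
\begin{enumerate}
\item[(i)] $\log A(w)\sim\kappa_-w^\gamma$ and
$\psi'(w)\sim\rho\sin\varphi$.
\item[(ii)] For $w\in\nu\NN$,
\begin{align*}
\chi_w&=A(w)\bigl(\cos\psi(w)+o(1)\bigr),\\
\chi_{w+\nu}-\chi_w&=\nu\rho\,A(w)\bigl(\cos(\psi(w)+\varphi)+o(1)\bigr).
\end{align*}
\end{enumerate}
\end{thm}

The proof is completed in \ref{ss-proof}, after three lemmas.

\begin{remark} {\it The case of the plane.}
For $D=2$ we have $d_k=k+3$, $N=4$ and $a=1/(\sqrt3\,\pi\zeta(3)^2)$. The
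classical expansions of the Euler product and of MacMahon's product
\cite{W} give, in any sector $|\arg\epsilon|\leq\mathrm{const}<\pi/2$,
\[
\Phi(\epsilon)=-\frac{\zeta(3)}{\epsilon^2}-\frac{\pi^2}{2\epsilon}
-\frac{19}{12}\log\epsilon+\frac32\log2\pi-\zeta'(-1)+o(1).
\]
So for even $w$, with $\rho=(2\zeta(3)/w)^{1/3}$, the theorem reads
\[
\chi_w=a'\rho^{\frac{101}{12}}\,e^{\frac{3w\rho}4-\frac{\pi^2}{4\rho}}
\left(\cos\Bigl(\sqrt3\Bigl(\frac{3w\rho}4+\frac{\pi^2}{4\rho}\Bigr)
+\frac{29\pi}{36}\Bigr)+o(1)\right),
\]
where
$a'=a\,(2\pi)^{3/2}\exp\bigl(\pi^4/(48\zeta(3))-\zeta'(-1)\bigr)$.
This explicit form is not used below.
\end{remark}

\subsection{An inequality}
The following lemma locates the maxima of the integrand in \eqref{e-int}.

\begin{lemma}\label{l-cos}
For all $s\in\RR^D$,
\[
-\re\prod_{k=1}^D\frac1{1+\ii s_k}\leq\cos^{D+1}\varphi,
\]
with equality only for $s=\pm(\tan\varphi)\one$.
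\end{lemma}

\begin{proof}
Write $s_k=\tan\alpha_k$ with $|\alpha_k|<\pi/2$. The left-hand side is
\[
-\cos(\alpha_1+\cdots+\alpha_D)\prod_{k=1}^D\cos\alpha_k,
\]
and we may assume that it is positive. Then there is $\alpha_0$ with
$|\alpha_0|<\pi/2$ such that $\alpha_0+\cdots+\alpha_D$ is an odd multiple
of $\pi$, and the expression equals $\prod_{k=0}^D\cos\alpha_k$. The mean
$\bar\alpha$ of $\alpha_0,\dots,\alpha_D$ is an odd multiple of $\varphi$
lying in $(-\pi/2,\pi/2)$. Since $\log\cos$ is strictly concave on this
interval, the product is at most
$\cos^{D+1}\bar\alpha\leq\cos^{D+1}\varphi$. Equality forces all $\alpha_k$
to be $\varphi$, or all to be $-\varphi$.
\end{proof}

\subsection{The integrand away from the maxima}
We use the flat invariant distance on $\mathrm U(1)^D$.

\begin{lemma}\label{l-minor}
For every $\delta>0$ there is $\eta>0$ with the following property. If $r$
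is small enough and $x=e^{\ii\beta}\in\TT$ is at distance at least
$\delta r$ from both points $e^{\pm\ii r\tan\varphi}\one$, then
\[
\re L(r\one+\ii\beta)\leq(\lambda\cos^{D+1}\varphi-\eta)\,r^{-D}.
\]
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of pairs $(r,x)$ obeying the distance
condition, with $r\to0$ and
\begin{equation}\label{e-contra}
\liminf r^D\re L(z)\geq\lambda\cos^{D+1}\varphi,\qquad z=r\one+\ii\beta.
\end{equation}
Pass to a subsequence along which $\mathrm{dist}(x^m,\one)/r$ has a limit
in $[0,\infty]$ for every $m\in\ZZ$. By the triangle inequality, the $m$
for which the limit is finite form a subgroup $\ell\ZZ$, with $\ell\geq0$.

Fix $m\geq1$. In \eqref{e-char}, $R(mz)$ and $R_0(mz)$ stay bounded. Each
factor $r/|1-e^{-mz_k}|$ is at most $r/(1-e^{-mr})$, so it is bounded too.
If $m\notin\ell\ZZ$, the smallest of these factors tends to zero. Hence
$r^Df(mz)\to0$.

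If $\ell>0$, pass to a further subsequence with
$x^\ell=\exp(\ii\ell r(s+o(1)))$ for some $s\in\RR^D$. For a positive
multiple $m$ of $\ell$ we then have $e^{-mz_k}=1-mr(1+\ii s_k)+o(r)$. Thus
$R(mz)\to c$ and
\[
r^Df(mz)\to c\,m^{-D}\prod_k(1+\ii s_k)^{-1}.
\]

By Lemma \ref{l-char}, $|r^Df(mz)|\leq C_2m^{-D}$ for all $m$. So we may
pass to the limit term by term in the series \eqref{e-L}. The limit of
$r^DL(z)$ is $0$ if $\ell=0$, and otherwise it is
\[
-\lambda\,\ell^{-D-1}\prod_k(1+\ii s_k)^{-1}.
\]
By Lemma \ref{l-cos}, this is compatible with \eqref{e-contra} only if
$\ell=1$ and $s=\pm(\tan\varphi)\one$. But then $x$ is at distance $o(r)$
from one of the two excluded points, a contradiction.
\end{proof}

\subsection{The saddle point}
Let $\mathcal U\subset\CC\times\ft_\CC$ be the set of $(u,v)$ such that
$|u-e^{\ii\varphi}|$ and all $|v_k|$ are less than $\frac18\cos\varphi$.
Define
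\begin{align*}
S_w(u,v)&=\rho^D\bigl(w\rho u+L(\rho(u\one+\ii v))\bigr),\\
S(u,v)&=\lambda\Bigl(Du-\prod_{k=1}^D(u+\ii v_k)^{-1}\Bigr).
\end{align*}

\begin{lemma}\label{l-major}
The functions $S_w$ are holomorphic on $\mathcal U$ and converge uniformly
to $S$ as $w\to\infty$. For large $w$, the function $S_w$ has a critical
point $(u_w,0)$ which depends smoothly on $w$ and tends to
$(e^{\ii\varphi},0)$. For $(\xi,v)\in\RR\times\ft$ near $0$,
\begin{equation}\label{e-taylor}
S(e^{\ii\varphi}+\ii\xi,v)=\lambda(D+1)e^{\ii\varphi}
-e^{-\ii\varphi}q(\xi,v)+O(|(\xi,v)|^3).
\end{equation}
\end{lemma}

\begin{proof}
Let $z=\rho(u\one+\ii v)$ with $(u,v)\in\mathcal U$. The eigenvalues of
$g(z)$ on $\g_k$ have the form $\exp(-\rho(ku+\ii\mu(v)))$, where $\mu$ is
a weight of $\g_k$. For $k\geq1$ we have $|\mu(v)|\leq3k\max_l|v_l|$, so
their moduli are at most $\exp(-\frac12k\rho\cos\varphi)$. Hence $f(mz)$ is
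holomorphic on $\mathcal U$, formula \eqref{e-char} persists there, and
$|\rho^Df(mz)|\leq Cm^{-D}$ with $C$ independent of $m$ and $\rho$. For
fixed $m$, \eqref{e-char} shows that
\[
\rho^Df(mz)\to c\,m^{-D}\prod_k(u+\ii v_k)^{-1}
\]
uniformly. Summing over $m$ and using $w\rho^{D+1}=D\lambda$, we get
$S_w\to S$. By Cauchy's estimates, all derivatives converge uniformly on
compact subsets.

Since $\sum v_k=0$,
\[
S(u,v)=\lambda\Bigl(Du-u^{-D}+\frac12u^{-D-2}\sum_kv_k^2\Bigr)+O(|v|^3).
\]
At $u=e^{\ii\varphi}$ we have $u^{-D-1}=-1$, and \eqref{e-taylor} follows.
In particular $e^{\ii\varphi}$ is a simple zero of $\partial_uS(u,0)$. By
Hurwitz's theorem, $\partial_uS_w(u,0)$ has exactly one zero $u_w$ in a
small fixed disc around $e^{\ii\varphi}$, this zero is simple, and
$u_w\to e^{\ii\varphi}$. It is smooth in $w$ by the implicit function
theorem. Finally, $S_w$ is $\mathsf W$-invariant in $v$, and $\ft$ has no
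non-zero invariant linear form. Thus $\partial_vS_w(u,0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t-asym}}\label{ss-proof}
Set $\epsilon_w=\rho u_w$. Then $\Phi'(\epsilon_w)=-w$ and
\[
F(w)=\rho^{-D}S_w(u_w,0)\sim\lambda(D+1)e^{\ii\varphi}\rho^{-D},
\qquad F'(w)=\epsilon_w.
\]
Since $\lambda(D+1)\rho^{-D}\cos\varphi=\kappa_-w^\gamma$, this proves (i).

For (ii) we apply \eqref{e-int} with $r=\re\epsilon_w\sim\rho\cos\varphi$.
Let $U_+\subset\TT$ be the set of points with
\[
z=\epsilon_w\one+\ii\rho(\xi\one+v),\qquad (\xi,v)\in\RR\times\ft,\quad
|(\xi,v)|\leq\delta_0,
\]
and let $U_-$ be its complex conjugate. The real part of
$e^{-\ii\varphi}q$ is positive definite. By Lemma \ref{l-major} we may
therefore fix $\delta_0>0$ and $\eta_0>0$ so that, for all large $w$, the
sets $U_\pm$ are disjoint and
\begin{equation}\label{e-gauss}
\re\bigl(S_w(u_w+\ii\xi,v)-S_w(u_w,0)\bigr)\leq-\eta_0|(\xi,v)|^2
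\end{equation}
for $|(\xi,v)|\leq\delta_0$.

We have $\im\epsilon_w=r\tan\varphi+o(r)$. So Lemma \ref{l-minor} applies
outside $U_+\cup U_-$, with some fixed $\delta$. On the other hand,
\[
\re\Phi(\epsilon_w)\sim-\lambda\rho^{-D}\cos D\varphi
=\lambda\rho^{-D}\cos\varphi\sim\lambda r^{-D}\cos^{D+1}\varphi.
\]
As $B$ is bounded, the complement of $U_+\cup U_-$ contributes
$O(e^{\re F(w)-\eta r^{-D}/2})$ to \eqref{e-int}. This is $o(\rho^jA(w))$
for every $j$.

On $U_+$ we have
\[
dx=\frac\nu{2\pi}\,\rho^{1+\dim\ft}\,d\xi\,dv,\qquad
w\epsilon+L(z)=\rho^{-D}S_w(u_w+\ii\xi,v).
\]
Substitute $(\xi,v)=\rho^{D/2}(\xi',v')$ and put $\sigma=\rho^{1+D/2}$. For
fixed $(\xi',v')$, Taylor's formula and Lemma \ref{l-major} give
\begin{align*}
w\epsilon+L(z)-F(w)&\to-e^{-\ii\varphi}q(\xi',v'),\\
\rho^{-D}\sigma^{\dim\ft-\dim\h}B(z)&\to(-e^{\ii\varphi})^D\Delta(v')^2.
\end{align*}
In the second line we used that $\Delta^2$ is homogeneous of degree
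$\dim\h-\dim\ft$. The left-hand side of that line is bounded on $U_+$ by a
constant times $\Delta(v')^2$. Together with \eqref{e-gauss}, this allows
us to use dominated convergence. The contribution of $U_+$ to \eqref{e-int}
is thus asymptotic to
\[
\frac\nu{2\pi|\mathsf W|}\,(-\rho e^{\ii\varphi})^D\sigma^Ne^{F(w)}
\int_{\RR\times\ft}\exp\bigl(-e^{-\ii\varphi}q(\xi',v')\bigr)\Delta(v')^2\,
d\xi'\,dv'.
\]
For $\tau>0$, scaling gives
$\int e^{-\tau q}\Delta^2=\tau^{-N/2}\int e^{-q}\Delta^2$. By analytic
continuation this holds for $\re\tau>0$. Taking $\tau=e^{-\ii\varphi}$, we
find that $U_+$ contributes $\frac12A(w)e^{\ii\psi(w)}(1+o(1))$. The set
$U_-$ contributes the complex conjugate. This proves the formula for
$\chi_w$.

The difference $\chi_{w+\nu}-\chi_w$ is given by the same integral, with
the same $r$, and with an extra factor $e^{\nu\epsilon}-1$. This factor is
bounded on $\TT$ and is $O(\rho)$ on $U_+$. For fixed $(\xi',v')$ it is
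asymptotic to $\nu\rho e^{\ii\varphi}$. The same argument gives the second
formula. \hfill$\square$

\begin{cor}\label{c-euler}
There is a subset $E$ of density one in $\nu\NN$ along which
$\log|\chi_w|\sim\kappa_-w^\gamma$. Each sign of $\chi_w$ occurs with
density $1/2$. Along all of $\nu\NN$ we have
$\log(|\chi_w|+|\chi_{w+\nu}|)\sim\kappa_-w^\gamma$.
\end{cor}

\begin{proof}
Cut a half-line into consecutive intervals on which $\psi$ increases by
$2\pi$. By Theorem \ref{t-asym} (i), their lengths tend to infinity and are
$o(w)$, and on each of them $\psi'$ is constant up to a factor $1+o(1)$.
Hence the numbers $\psi(w)$, $w\in\nu\NN$, are equidistributed modulo
$2\pi$.

Let $e_w=\chi_w/A(w)-\cos\psi(w)$, so that $e_w\to0$. Let $E$ be the set of
large $w\in\nu\NN$ with $|\cos\psi(w)|>\max(2|e_w|,1/w)$. It has density
one. For $w\in E$, the number $\chi_w$ has the sign of $\cos\psi(w)$ and
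$A(w)/(2w)\leq|\chi_w|\leq2A(w)$. This proves the first two claims. The
last one follows from the two formulas of Theorem \ref{t-asym} (ii), since
$\max(|\cos\psi|,|\cos(\psi+\varphi)|)\geq\sin(\varphi/2)$.
\end{proof}

\section{Growth of the cohomology}\label{s-growth}

\subsection{The size of the complex}
The next lemma gives the upper bound in Theorem \ref{t-main}. It also shows
that the cohomology cannot fit into low degrees.

\begin{lemma}\label{l-size}\
\begin{enumerate}
\item[(i)] $\log\dim C(\g)_w\leq(\kappa_++o(1))w^\gamma$.
\item[(ii)] There is $b_0>0$ such that, for large $w$, the part of
$C(\g)_w$ of degree at most $b_0w^\gamma$ has dimension at most
$\exp(\frac12\kappa_-w^\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<s\leq1$ and $0<r\leq1$, the part of $C(\g)_w$ of degree at most $p$
has dimension at most
\begin{equation}\label{e-bound}
s^{-p}e^{wr}\prod_{k\geq-1}(1+se^{-kr})^{d_k}.
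\end{equation}
The factors with $k\leq0$ are bounded.

(i) Take $s=1$. By Lemma \ref{l-char} and dominated convergence, as
$r\to0$,
\[
\sum_{k\geq1}d_k\log(1+e^{-kr})
=\sum_{m\geq1}\frac{(-1)^{m-1}}mf(mr\one)\sim(1-2^{-D})\lambda r^{-D}.
\]
Now choose $r^{D+1}=(1-2^{-D})D\lambda/w$.

(ii) The logarithm of \eqref{e-bound} is at most
$p\log(1/s)+wr+C_2sr^{-D}+O(1)$. With $r=\delta w^{-1/(D+1)}$,
$s=\delta^{D+1}$ and $p\leq b_0w^\gamma$, this is at most
\[
\bigl(b_0(D+1)\log(1/\delta)+(1+C_2)\delta\bigr)w^\gamma+O(1).
\]
Choose first $\delta$ and then $b_0$ small enough.
\end{proof}

\subsection{Relative and absolute cohomology}

\begin{lemma}\label{l-abs}
There is a constant $C_3$ such that, for $w\geq2$,
\[
\dim H^\bullet(\g,\h)_w\leq w^{C_3}\dim H^\bullet(\g)_w.
\]
\end{lemma}

\begin{proof}
The projection $\g\to\g_0=\h$ is $\h$-equivariant. It is thus a connection
on the $\h$-differential algebra $C(\g)$, whose basic subalgebra is
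$C(\g,\h)$. Cartan's theorem \cite{C} states that, in the presence of a
connection, the inclusion of the basic subalgebra in the equivariant
complex $(S\h^*\otimes C(\g))^\h$ is a quasi-isomorphism. Here $\h^*$ has
degree $2$. Giving $\h^*$ weight $0$, we see that the inclusion and the
differentials preserve the weight.

Filter the equivariant complex by the degree in $S\h^*$. As $\h$ acts
semisimply on $C(\g)_w$ and trivially on its cohomology, the spectral
sequence starts with $(S\h^*)^\h\otimes H^\bullet(\g)_w$. Hence
\[
\dim H^p(\g,\h)_w\leq\sum_{2j\leq p}\dim(S^j\h^*)^\h\cdot
\dim H^{p-2j}(\g)_w.
\]
By Lemma \ref{l-degree} only degrees $p\leq C_1w^\gamma$ occur, and
$\dim S^j\h^*$ is a polynomial in $j$.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}
(i) The upper bounds follow from Lemma \ref{l-size} (i), because
$C(\g,\h)\subset C(\g)$. The lower bounds for relative cohomology follow
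from $\dim H^\bullet(\g,\h)_w\geq|\chi_w|$ and Corollary \ref{c-euler}.
Lemma \ref{l-abs} transfers them to $H^\bullet(\g)$.

(ii) For large $K$, the set $E$ contains a weight $w$ with
$K/2\leq C_1w^\gamma\leq K$. By Lemma \ref{l-degree}, $H_w$ lies in degrees
at most $K$. By (i) its dimension is at least $e^{bK}$, with
$b=\kappa_-/(4C_1)$. A finitely generated graded commutative algebra with
$H^0=\CC$ has polynomial growth, so $H$ is not finitely generated.

(iii) If $w\in E$ and $\chi_w>0$, the even part of $H^\bullet(\g,\h)_w$ has
dimension at least $\exp((\kappa_--o(1))w^\gamma)$. By Lemma \ref{l-size}
(ii), it is non-zero in some degree greater than $b_0w^\gamma$. There are
infinitely many such $w$. The weights with $\chi_w<0$ give odd degrees in
the same way. As a graded vector space, $C(\g)_w$ has the tensor factor
$\wedge\h^*$, so its Euler characteristic is zero. Thus the even and odd
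parts of $H^\bullet(\g)_w$ have the same dimension, and the argument
applies to both. \hfill$\square$

\subsection{The Weyl algebra}
We return to the setting of \cite{FFS}. Let $D=2n$, let $\g$ be the
Hamiltonian algebra, and let $\mathcal A=\CC[[y_1,\dots,y_{2n},\hbar]]$
with the Moyal product. Its Lie algebra of continuous
$\CC[[\hbar]]$-linear derivations is $\mathfrak d=\mathcal A/\CC[[\hbar]]$,
with bracket $\hbar^{-1}(a\star b-b\star a)$. Let
$H^\bullet(\mathfrak d,\h)$ be the cohomology of continuous
$\CC[[\hbar]]$-multilinear relative cochains with values in $\CC[[\hbar]]$.
It supplies the characteristic classes of non-commutative formal geometry.

\begin{cor}
Let $g_p\leq\infty$ be the least number of generators of the
$\CC[[\hbar]]$-module $H^p(\mathfrak d,\h)$. There is $b'>0$ such that
$\sum_{p\leq K}g_p\geq e^{b'K}$ for all large $K$.
\end{cor}

\begin{proof}
The Moyal bracket with a quadratic polynomial equals the Poisson bracket.
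So the relative complex of $\mathfrak d$ is $C(\g,\h)[[\hbar]]$, with a
differential that reduces modulo $\hbar$ to that of $C(\g,\h)$.
Multiplication by $\hbar$ gives exact sequences
\[
0\to H^p(\mathfrak d,\h)/\hbar H^p(\mathfrak d,\h)\to H^p(\g,\h)\to
\ker\bigl(\hbar|H^{p+1}(\mathfrak d,\h)\bigr)\to0.
\]
On a $\CC[[\hbar]]$-module with $g$ generators, the kernel and the cokernel
of $\hbar$ have dimension at most $g$. Hence
$\dim H^p(\g,\h)\leq g_p+g_{p+1}$, and Theorem \ref{t-main} (ii) applies.
\end{proof}

The Chern--Weil classes, in terms of which the local
Riemann--Roch--Hirzebruch theorem is stated, form a finitely generated
$\CC[[\hbar]]$-algebra. By the corollary, $H^\bullet(\mathfrak d,\h)$ is
not finitely generated over it, either as a module or as an algebra.

\end{document}
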